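\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\GG}{\mathsf{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\per}{per}

\title[Marked heat traces in negative curvature]{Marked heat traces and spectra of covers determine negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

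\begin{document}
\begin{abstract}
We prove that a closed negatively curved manifold of any dimension is determined up to isometry by the contributions of its free homotopy classes to the heat trace. The marked length spectrum conjecture of Burns and Katok is the classical limit of this statement. No pinching, genericity, analyticity or closeness of the metrics is assumed. When the fundamental group is cubulated, it follows that the Laplace spectra of the finite covers determine the metric. The proof constructs an intertwining operator with finite propagation between the Laplacians of the universal covers, by means of a Hartogs-type extension theorem on their product.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about recovering a negatively curved metric, globally and in any dimension, from spectral data labelled by free homotopy classes.

The infinitesimal form of the problem is the injectivity of the X-ray transform on divergence-free symmetric tensors. This holds in negative curvature \cite{GK,CS} and on Anosov surfaces \cite{PSU,Gu}. The best known global form is the conjecture of Burns and Katok \cite{BuKa} that the marked length spectrum determines a closed negatively curved manifold. It is known for surfaces \cite{Ot,Cr} (and for Anosov surfaces \cite{GLP}), when one metric is locally symmetric \cite{Ha,BCG}, and for nearby metrics \cite{GL}. Without a marking there are recent local results \cite{Hu,DDMO}, but global uniqueness fails \cite{Su}.

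Let $M=\Gamma\backslash X$ be a smooth closed connected manifold of negative sectional curvature, with universal cover $X$. Let $p_t$ be the heat kernel of $X$ and $C_\gamma$ the centralizer of $\gamma\in\Gamma$. The heat trace of $M$ is the sum, over conjugacy classes, of the \emph{marked heat traces}
\[
\Theta_\gamma(t)=\int_{C_\gamma\backslash X}p_t(x,\gamma x)\,dx .
\]
As $t\to0$, the quantity $-4t\log\Theta_\gamma(t)$ tends to $\ell(\gamma)^2$, where $\ell(\gamma)$ is the length of the closed geodesic in the class $\gamma$. Our main result is the following.

\begin{theo}\label{main}
Let $M_1,M_2$ be closed negatively curved manifolds of dimension $n\geq2$, with fundamental groups identified with a group $\Gamma$. If $\Theta^1_\gamma=\Theta^2_\gamma$ for all $\gamma\neq1$, then the identification is induced by an isometry $M_1\to M_2$.
\end{theo}

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. For such groups the marked traces can be read from ordinary spectra.

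\begin{corr}\label{covers}
Let $M_1,M_2$ be closed negatively curved manifolds with the same cubulated fundamental group $\Gamma$. Suppose that for each subgroup of finite index, the two associated covers have the same Laplace spectrum on functions. Then $M_1$ and $M_2$ are isometric.
\end{corr}

This applies to every negatively curved metric on a closed hyperbolic $3$-manifold, on a closed arithmetic hyperbolic manifold of simplest type in any dimension \cite{BW}, and on a Gromov--Thurston manifold \cite{Gi}. Twisted spectra were used earlier to decide isometry for manifolds with a common quotient \cite{CP}, and to recover the conformal class of a surface \cite{CPS}.

The proof needs only part of the data. Let $G_s$, $s>0$, be the Green kernel of $L=s^2-\Delta$ on $X$, where $\Delta=\operatorname{tr}\nabla^2$. Set
\[
\ell_s(\gamma)=-\lim_{N\to\infty}\tfrac1N\log G_s(x,\gamma^Nx).
\]
The marked heat traces determine $\ell_s$ for large $s$, and $\ell_s/s\to\ell$ as $s\to\infty$ (Proposition \ref{martin}). Theorem \ref{main} therefore follows from

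\begin{theo}\label{green}
If $\ell^1_s=\ell^2_s$ on $\Gamma\setminus\{1\}$ for all large $s$, then there is a $\Gamma$-equivariant isometry $X_1\to X_2$.
\end{theo}

For $n=2$ these statements follow from \cite{Ot,Cr}; to our knowledge they are new for $n\geq3$. We do not prove the Burns--Katok conjecture itself, since the proof uses the exact functions $\ell_s$ and not just their asymptotics. It also uses the strict convexity of horospheres, so it does not cover general Anosov manifolds.

Here is the plan. In Section \ref{sec2} we define an invariant function $r\geq0$ on $X_1\times X_2$. It suffices to show that $r$ has a zero over each point of $X_2$. In Section \ref{sec3} the Martin kernels of the two metrics are patched into an approximate solution of $L_1V=L_2V=0$ near infinity in $Z=\Gamma\backslash(X_1\times X_2)$. For this system, negative curvature plays the role of strict pseudoconvexity. By the weighted $L^2$ method of \cite{AV,Ho1} we correct $V$ to an exact solution. This gives a compactly supported kernel that intertwines $\ker L_1$ and $\ker L_2$, and the kernel continues analytically to all $s^2\in\cc$. Section \ref{sec4} bounds it at high energy. In Section \ref{sec5} we turn it into a wave that reaches a point $x$ no earlier than time $r(x,y)$, up to a small error, and we conclude with Tataru's theorem \cite{Ta}. This last step is borrowed from the boundary control method \cite{BeKu,KKL}, which S\'a Barreto \cite{SB} carried out at infinity on asymptotically hyperbolic manifolds. Zelditch \cite{Ze} studied intertwiners of Laplacians in the class of Fourier integral operators.

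\section{Martin kernels and the function $r$}\label{sec2}

After multiplying both metrics by the same constant, we assume that the curvatures are at most $-1$. We write $d_p=d(p,\cdot)$, $b_\xi$ for a Busemann function decreasing towards $\xi\in\pl X$, and $(p|q)_x$ for the Gromov product. We fix a base point $o$. The notation $A\asymp B$ means $C^{-1}B\leq A\leq CB$.

\subsection{Transport along rays}
Call a family of tensor fields $E_p$ on $\{d_p\geq1\}$, $p\in X$, \emph{tame} if its covariant derivatives of each order $k\ge0$ are uniformly bounded and
\[
|E_p-E_q|(x)\leq C_\theta e^{-\theta(p|q)_x}\quad\text{for all }\theta<1,\text{ whenever }(p|q)_x\geq2 .
\]
Products of tame families are tame, and so are derivatives, by interpolation on unit balls. Recall that $\nabla^2d_p\geq g$ on $(\nabla d_p)^\perp$. The family $\nabla d_p$ is tame: the angle bound follows from comparison, and the derivative bounds from differentiating the Riccati equation.

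\begin{lemm}\label{transport}
Suppose that $E_p=\cjg\nabla d_p,\nabla F_p\cjd$ is tame and that the $F_p$ have uniformly bounded derivatives on $\{1\leq d_p\leq2\}$. Then $dF_p$ is tame.
\end{lemm}
\begin{proof}
Along a ray from $p$, the tensor $W=\nabla^kF_p$ satisfies $W'+\mc UW=\nabla^kE_p$, up to bounded multiples of $\nabla^lF_p$ with $1\leq l<k$. Here $\mc U$ is $\nabla^2d_p$ acting as a derivation. The purely radial component of $W$ is a derivative of $E_p$, and $\mc U\geq1$ on the other components. So $W$ is bounded, by induction on $k$.

Now let $T=(p|q)_x\geq 3$. The derivative of $F_p-F_q$ along $\nabla d_p$ is $E_p-E_q-\cjg\nabla d_p-\nabla d_q,\nabla F_q\cjd$. At distance $t\leq T-3$ from $x$, this function and its gradient are $O(e^{-\theta(T-t)})$. The equation for $k=1$ then gives
\[
|d(F_p-F_q)|(x)\leq Ce^{-\theta T}+C\int_0^{T-3}e^{-t}e^{-\theta(T-t)}dt\leq Ce^{-\theta T}.\qedhere
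\]
\end{proof}

For $d(p,x)\geq1$, let $J(p,x)$ be the volume density in polar coordinates at $p$, and put $J=1$ for $d(p,x)<1$. Thus $J^{-1}(p,\cdot)$ has bounded integral over any shell of bounded width centred at $p$. The function $J$ is symmetric, and the radial derivative of $\log J(p,\cdot)$ is $\Delta d_p$. Hence $d\log J(p,\cdot)$ is tame, and the limit
\[
j_\xi=\lim_{p\to\xi}\big(\log J(p,\cdot)-\log J(p,o)\big)
\]
exists. Integrating $\Delta d_p-\Delta d_q$ along $[q,x]$ shows that
\begin{equation}\label{mult}
J(p,x)\asymp J(p,q)J(q,x)\quad\text{if $q$ is at bounded distance from }[p,x].
\end{equation}

\subsection{Martin kernels for large $s$}
We need a H\"older exponent for the Martin kernel that does not depend on $s$.

\begin{lemm}\label{bernstein}
For large real $s$ and each $\xi\in\pl X$ there is a smooth real function $S_\xi$ such that $Le^{-S_\xi}=0$ and, uniformly as $s\to\infty$,
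\begin{equation}\label{Sasymp}
\begin{gathered}
\nabla S_\xi=s\nabla b_\xi+O(1),\qquad \nabla^2S_\xi=s\nabla^2b_\xi+o(s),\\
\cjg\nabla b_\xi,\nabla S_\xi\cjd=s+\tfrac12\Delta b_\xi+o(1).
\end{gathered}
\end{equation}
If $q$ is real, $L(qe^{-S_\xi})=0$ and $|q|\leq1$ on $B(x,T)$ with $T\geq3$, then $|\nabla q(x)|\leq C_se^{-T/2}$.
\end{lemm}
\begin{proof}
Write $b=b_\xi$ and $\pl_b=\cjg\nabla b,\nabla\,\cdot\,\cjd$, and recall that $0\leq\Delta b\leq C_b$. We must solve $\Delta S-|\nabla S|^2+s^2=0$, and we look for $S=\kappa b+f$ with $\kappa\in[s,s+C_b]$. Take a smooth function $h$ with $0\leq h\leq2s$ and $h(t)=t$ for $0\le t\leq s$. For $\eps>0$ consider
\begin{equation}\label{damped}
\Delta f-2\kappa\pl_bf-h(|\nabla f|^2)+E=\eps f,\qquad E=\kappa\Delta b+s^2-\kappa^2 .
\end{equation}
Here $|E|+|\nabla E|\leq Cs$. On a ball centred at $o$, the problem with zero boundary values has a unique solution. It depends continuously on $\kappa$ and satisfies $|\eps f|\leq Cs$. Since $E\geq0$ for $\kappa=s$ and $E\leq0$ for $\kappa=s+C_b$, some $\kappa$ gives $f(o)=0$. Letting the ball grow, we get a solution on $X$ with bounded derivatives and $f(o)=0$.

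Put $P=|\nabla f|^2$. Along an Omori--Yau maximizing sequence for $P$, Bochner's formula gives
\[
o(1)\geq|\nabla^2f|^2+2\kappa\big(P-(\pl_bf)^2\big)-CP-Cs\sqrt P .
\]
By \eqref{damped}, $2\kappa(\pl_bf)^2\leq n\kappa^{-1}|\nabla^2f|^2+Cs$. So $P\leq C$ for large $s$, and then $h(P)=P$. Letting $\eps\to0$ along a subsequence gives $S_\xi$ and the first estimate in \eqref{Sasymp}.

For the other two, put $f=S_\xi-sb$ and consider $s\big(f(\exp_x(z/s))-f(x)\big)$, for any sequence of $x,\xi$ and $s\to\infty$. A subsequence converges locally in $C^2$ to a function $\tilde f$ on $\rr^n$ with bounded gradient, solving $\Delta\tilde f-2\pl_1\tilde f+\lim\Delta b(x)=0$. Bounded solutions of $\Delta v=2\pl_1v$ are constant, since the symbol vanishes only at the origin. So $\tilde f$ is linear, which proves \eqref{Sasymp}.

Finally, $q$ is annihilated by $\mc D=\Delta-2\cjg\nabla S_\xi,\nabla\,\cdot\,\cjd$, so $|\nabla q|\leq C_s$ on $B(x,T-1)$. Let $\rho=(1+d_x^2)^{1/2}$, and let $z$ maximize $e^{-\rho/2}|\nabla q|$ on the closure of that ball. We are done if $d(x,z)\geq T-2$ or if the maximum is zero. Otherwise $|\nabla q|\leq2|\nabla q(z)|$ on $B(z,1)$, and the same rescaling gives $|\pl_bq(z)|=o(|\nabla q(z)|)$. Bochner's formula then yields, at $z$,
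\[
\mc D|\nabla q|\geq|\nabla q|^{-1}(\mathrm{Ric}+2\nabla^2S_\xi)(\nabla q,\nabla q)\geq(2-o(1))s|\nabla q| .
\]
But maximality gives $\mc D|\nabla q|\leq|\nabla q|\,e^{-\rho/2}\mc De^{\rho/2}\leq(s+C)|\nabla q|$. This is a contradiction for large $s$.
\end{proof}

A \emph{boundary cocycle} is a $\Gamma$-equivariant family $F_\xi$, $\xi\in\pl X$, of smooth functions modulo constants such that $|dF_\xi|\leq C$ and $|dF_\xi-dF_\eta|(x)\leq Ce^{-(\xi|\eta)_x/2}$. Its periods are $\per_F(\gamma)=F_{\gamma^+}(x)-F_{\gamma^+}(\gamma x)$, where $\gamma^+$ is the attracting fixed point. Both $b$ and $j$ are boundary cocycles, and $\per_b=\ell$.

\begin{prop}\label{martin}
For large $s$, the family $S_\xi$ is a boundary cocycle. With constants depending on $s$, and for $d=d(x,p)\geq1$,
\begin{equation}\label{Gsize}
C^{-1}e^{-(s+1/8)d}\leq J(x,p)^{1/2}G_s(x,p)\leq Ce^{-(s-1/8)d}.
\end{equation}
If moreover $p$ is at bounded distance from $[x,\xi)$, then
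\begin{equation}\label{Ggrad}
|\nabla_x\log G_s(x,p)+\nabla S_\xi(x)|\leq Ce^{-d/2}.
\end{equation}
The number $\ell_s(\gamma)$ equals $\per_S(\gamma)$ and is determined by the $\Theta_{\gamma^N}$, $N\geq1$. As $s\to\infty$,
\begin{equation}\label{periods}
\ell_s(\gamma)=s\ell(\gamma)+\tfrac12\per_j(\gamma)+o(1).
\end{equation}
\end{prop}
\begin{proof}
We use two theorems of Ancona \cite{An}. First, the Martin compactification of $L$ is $X\cup\pl X$. Second, $\hat G=\min(G_s,1)$ satisfies $\hat G(x,z)\asymp\hat G(x,y)\hat G(y,z)$ when $y$ is at bounded distance from $[x,z]$.

By the last part of Lemma \ref{bernstein}, $e^{-S_\xi}$ is a minimal positive solution. So it is a multiple of the Martin kernel at some point $\eta$. That kernel is unbounded along a ray to $\eta$, whereas $e^{-S_\xi}\to0$ along every ray not ending at $\xi$. Hence $\eta=\xi$, and $S$ is equivariant.

For $p$ near $[x,\xi)$, Ancona's inequality now gives $G_s(x,p)\asymp e^{S_\xi(p)-S_\xi(x)}$. With \eqref{Sasymp} and \eqref{mult}, this proves \eqref{Gsize}, $\ell_s=\per_S$ and \eqref{periods}. By the maximum principle, $q=G_s(\cdot,p)e^{S_\xi}$ satisfies $q\leq Ce^{S_\xi(p)}\leq Cq(x)$ outside $B(p,1)$. Lemma \ref{bernstein} then gives \eqref{Ggrad}. Using the same $p$ for two points $\xi,\eta$ shows that $S$ is a boundary cocycle.

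Let $\bar x$ be the projection of $x$ to the axis of $\gamma$. For large $N$, the segment $[x,\gamma^Nx]$ passes near $\bar x$ and $\gamma^N\bar x$. So $G_s(x,\gamma^Nx)\asymp\hat G(x,\bar x)^2e^{-N\ell_s(\gamma)}$, and by \eqref{Gsize},
\[
\int_0^\infty e^{-s^2t}\Theta_{\gamma^N}(t)\,dt=\int_{C_\gamma\backslash X}G_s(x,\gamma^Nx)\,dx\asymp e^{-N\ell_s(\gamma)}.\qedhere
\]
\end{proof}

\subsection{Comparing two metrics}
From now on we assume the hypothesis of Theorem \ref{green}. We use $x$ for points of $X_1$ and $y$ for points of $X_2$, and we identify the two boundaries. By \eqref{periods}, each of the pairs $(b^1,b^2)$, $(j^1,j^2)$ and $(S^1,S^2)$ has equal periods.

The Livsic theorem, in the form given by Ledrappier \cite{Le}, says that H\"older cocycles on $\Gamma\times\pl\Gamma$ with equal periods are H\"older cohomologous. So for each such pair the additive constants can be chosen so that
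\[
\Phi_\xi(x,y)=F^2_\xi(y)-F^1_\xi(x)
\]
is continuous and $\Gamma$-invariant in $(\xi,x,y)$. For $F=b$ we call this function $\beta_\xi(x,y)$.

The expression $\beta_\xi+\beta_\eta-2(\xi|\eta)_y+2(\xi|\eta)_x$ does not depend on $(x,y)$. It is a continuous invariant function of the pair $\xi\neq\eta$, hence constant. After adding a constant to $\beta$,
\begin{equation}\label{moebius}
\beta_\xi(x,y)+\beta_\eta(x,y)=2(\xi|\eta)_y-2(\xi|\eta)_x .
\end{equation}
Take $\eta$ opposite to $\xi$, first through $y$ and then through $x$. This gives the second equality in
\[
r(x,y):=\max_\xi\beta_\xi(x,y)=\max_\xi\big(-\beta_\xi(x,y)\big).
\]
This is the distance between visual metrics considered by Biswas \cite{Bi}. It is nonnegative and $1$-Lipschitz in each variable, and
\begin{equation}\label{rough}
|d(x,x')-d(y,y')|\leq r(x,y)+r(x',y').
\end{equation}
In particular $r$ is proper on $Z=\Gamma\backslash(X_1\times X_2)$. Following the gradient of a maximizing Busemann function, we also see that
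\begin{equation}\label{ray}
\text{from each $x$ there is a ray along which $r(\cdot,y)$ grows at unit speed.}
\end{equation}

\begin{lemm}\label{compare}
Let $\Phi$ be as above. On any set where $r$ is bounded,
\begin{equation}\label{holder}
|\Phi_\xi-\Phi_\eta|(x,y)\leq Ce^{-(\xi|\eta)_x/2}.
\end{equation}
Suppose that $r(x,y')$ is bounded, and let $\xi$ be the endpoint of the ray from $y'$ through $y$. Then, for $(x_1,y_1)$ at bounded distance from $(x,y)$,
\begin{equation}\label{model}
r(x_1,y_1)=d(y',y_1)-\beta_\xi(x_1,y')+O(e^{-r(x,y)/2}).
\end{equation}
\end{lemm}
\begin{proof}
We may assume that $(\xi|\eta)_x$ is large. Let $x_k$ be obtained by moving $x$ a distance $k$ directly away from $\xi$, and choose $y_k$ with $r(x_k,y_k)$ bounded and $y_0=y$. By convexity of $b_\eta$ and \eqref{moebius}, the products $(\xi|\eta)$ at $x_k$ and $y_k$ are at least $(\xi|\eta)_x+k/2-C$. So $(\Phi_\xi-\Phi_\eta)(x_k,y_k)\to0$, by invariance and uniform continuity. Summing the increments gives \eqref{holder}.

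For \eqref{model}, write $-\beta_\eta(x_1,y_1)=-\beta_\eta(x_1,y')+2(y_1|\eta)_{y'}-d(y',y_1)$. The product $(y_1|\eta)_{y'}$ is at most $d(y',y_1)$, with equality for one $\eta$. That point, and any maximizer, satisfies $(\xi|\eta)_{y'}\geq r(x,y)-C$. Now apply \eqref{holder}.
\end{proof}

Applied to $F=j$, the construction also gives
\begin{equation}\label{jac}
|j^2_\xi(y)-j^1_\xi(x)|\leq C(1+r(x,y)).
\end{equation}

The main term in \eqref{model} is a Busemann function of $x_1$ plus a distance function of $y_1$. Patch these local models with a partition of unity on $Z$ at unit scale. We obtain $\psi\in C^\infty(Z)$, with bounded derivatives, such that $|\psi-r|\leq Ce^{-r/2}$. By interpolation, $\psi$ is within $Ce^{-r/3}$ of each local model in $C^4$. So on $\{\psi>D\}$, with $D$ large, $\eps=Ce^{-D/3}$ and $i=1,2$,
\begin{equation}\label{psi}
\big||\nabla_i\psi|^2-1\big|+\big|\nabla|\nabla_i\psi|^2\big|\leq\eps,\qquad \nabla_i^2\psi\geq(1-\eps)g_i-d_i\psi\otimes d_i\psi ,
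\end{equation}
and all derivatives of $\psi$ of order at most $4$ that involve both variables are bounded by $\eps$.

\section{Intertwiners with finite propagation}\label{sec3}

Let $\la=s^2\in\cc$, where $s=\sigma+i\omega$ and $\sigma\geq0$. On $Z$ we have the commuting operators $L_i=\la-\Delta_i$. A \emph{cocycle} is a pair $u=(u_1,u_2)$ with $L_1u_2=L_2u_1$; an example is $\dd w=(L_1w,L_2w)$. Let $H(\la)$ be the space of compactly supported $L^2$ cocycles modulo $\dd H^2_{\rm comp}(Z)$. If $w$ has compact support and $\dd w$ is supported in $\{r\leq R\}$, then so is $w$. This follows from \eqref{ray} and unique continuation for the elliptic operator $L_1+L_2$.

A compactly supported cocycle defines equivariant operators with finite propagation,
\[
Uf(y)=\int_{X_1}u_1(x,y)f(x)\,dx,\qquad U'f(x)=\int_{X_2}u_2(x,y)f(y)\,dy .
\]
They map $\ker L_1$ to $\ker L_2$ and $\ker L_2$ to $\ker L_1$, and these maps depend only on the class $\uu\in H(\la)$.

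\subsection{A Carleman estimate}
Put $P_i=e^{\tau\psi}L_ie^{-\tau\psi}$, $\delta=\tau-\sigma$ and $m=(\tau^2+\omega^2)^{1/2}$. Write $\|v\|_1^2=\|\nabla v\|^2+m^2\|v\|^2$, with $L^2(Z)$ norms. We call $(s,\tau,D)$ \emph{admissible} if
\[
\delta\geq\tfrac14,\qquad m\geq C_0,\qquad e^{D/3}\geq C_0\tau/\delta ,
\]
where $C_0$ is a large constant fixed by the next proof. Increasing $\tau$ or $D$ preserves admissibility.

\begin{prop}\label{carleman}
There is $C$ such that, for admissible $(s,\tau,D)$ and $v,v_1,v_2\in C_c^\infty(\{\psi>D\})$,
\begin{align}
\delta\|v\|_1^2&\leq C\big(\|P_1v\|^2+\|P_2v\|^2\big),\label{car0}\\
\delta\big(\|v_1\|_1^2+\|v_2\|_1^2\big)&\leq C\big(\|P_1v_2-P_2v_1\|^2+\|P_1^*v_1+P_2^*v_2\|^2\big).\label{car1}
\end{align}
\end{prop}
\begin{proof}
With $\eps$ as in \eqref{psi}, the ratios $\tau\eps/\delta$ and $\tau/(\delta m^2)$ are small when $C_0$ is large. We first work in one of the two variables and drop its index. The symmetric and skew parts of $P$ are
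\[
A=-\Delta-\tau^2|\nabla\psi|^2+\sigma^2-\omega^2,\qquad B=2\tau\mc T+2i\sigma\omega,
\]
where $\mc T=\cjg\nabla\psi,\nabla\,\cdot\,\cjd+\frac12\Delta\psi$. Integration by parts gives
\[
\cjg[A,B]v,v\cjd=4\tau\int\nabla^2\psi(\nabla v,\nabla\bar v)+O(\tau+\tau^3\eps)\|v\|^2 .
\]
Let $Q=\|\nabla v\|^2-\|\cjg\nabla\psi,\nabla v\cjd\|^2$, so that $Q\geq-\eps\|\nabla v\|^2$. By \eqref{psi}, for any $0<\kappa\leq4$,
\begin{equation}\label{Pv}
\|Pv\|^2\geq\|Av\|^2+\|Bv\|^2+\kappa\tau Q-C\tau\eps\|\nabla v\|^2-C(\tau+\tau^3\eps)\|v\|^2 .
\end{equation}
Moreover,
\begin{align*}
\|\nabla v\|^2&=\cjg Av,v\cjd+\big(\tau^2-\sigma^2+\omega^2+O(\eps\tau^2)\big)\|v\|^2,\\
\|\cjg\nabla\psi,\nabla v\cjd\|^2&=\|\mc Tv\|^2+O(\|v\|^2)=(2\tau)^{-2}\|Bv-2i\sigma\omega v\|^2+O(\|v\|^2).
\end{align*}
Since $\tau(\tau^2-\sigma^2+\omega^2-\sigma^2\omega^2/\tau^2)=(\tau^2-\sigma^2)m^2/\tau\geq\delta m^2$, we get
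\begin{align*}
\tau Q&\geq\tfrac34\delta m^2\|v\|^2-m\big(\|Av\|+\|Bv\|\big)\|v\|-\|Bv\|^2\\
&\geq\tfrac12\delta m^2\|v\|^2-C\big(\|Av\|^2+\|Bv\|^2\big).
\end{align*}
Also $\delta\|\nabla v\|^2\leq\|Av\|^2+C\delta m^2\|v\|^2$. Taking $\kappa$ small and then $C_0$ large in \eqref{Pv}, we obtain $\delta m^2\|v\|^2\leq C\|Pv\|^2$.

Since $\cjg Av,v\cjd=\mathrm{Re}\cjg Pv,v\cjd=\mathrm{Re}\cjg P^*v,v\cjd$, the bound on $\delta\|\nabla v\|^2$ also holds with $P$ or $P^*$ in place of $A$. This proves \eqref{car0}, and it shows that $\delta\|v\|_1^2\leq C(\|P_iv\|^2+\|P_k^*v\|^2)$ for $\{i,k\}=\{1,2\}$.

The bracket on the right of \eqref{car1} equals
\[
\|P_2v_1\|^2+\|P_1^*v_1\|^2+\|P_1v_2\|^2+\|P_2^*v_2\|^2+2\,\mathrm{Re}\cjg[P_2,P_1^*]v_1,v_2\cjd .
\]
As $[P_1,P_2]=0$, we have $[P_2,P_1^*]=-4\tau[P_2,\mc T_1]$. Every term of this commutator contains a mixed derivative of $\psi$. So the last term above is $O(\tau\eps)\|v_1\|_1\|v_2\|_1$, and it can be absorbed.
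\end{proof}

\subsection{A Hartogs theorem}

\begin{prop}\label{hartogs}
There are constants $C,C_1$ such that the following holds for admissible $(s,\tau,D)$.

1) If $\dd w=0$ on $\{\psi>D\}$ and $e^{\tau\psi}w\in L^2$, then $w=0$ there.

2) If $u$ is a cocycle on $\{\psi>D\}$ with $e^{\tau\psi}u\in L^2$, then $u=\dd w$ on $\{\psi>D+C_1\}$, where $\|e^{\tau\psi}w\|_1\leq C\|e^{\tau\psi}u\|$.
\end{prop}
\begin{proof}
Let $v\in L^2(\{\psi>D\})$ solve either $P_1v=P_2v=0$, or the system $P_1v_2=P_2v_1$, $P_1^*v_1+P_2^*v_2=0$. We claim that, for uniform constants $\eta>0$ and $C_2\geq1$,
\begin{equation}\label{agmon}
\|e^{\eta(\psi-D)}v\|\leq C_2\|v\| .
\end{equation}
Both systems are elliptic. Interior estimates at scale $1/m$ show that, on $\{\psi>D+1\}$, $v\in H^2$ and $\|\nabla v\|\leq Cm\|v\|$. Put
\[
\zeta=\chi(\psi-D)\exp\big(\eta N\tanh((\psi-D)/N)\big),
\]
where $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. By density, Proposition \ref{carleman} applies to $\zeta v$. It gives $\|\zeta v\|_1\leq C\eta\|\zeta v\|_1+Cm\|v\|$. Take $\eta$ small and let $N\to\infty$ to obtain \eqref{agmon}.

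1) By repeated use of \eqref{agmon}, $e^{\tau\psi}w\in L^2$ for every $\tau$. Apply \eqref{car0} to $\chi(\psi-D)e^{\tau\psi}w$ and let $\tau\to\infty$. We get $w=0$ on $\{\psi>D+2\}$, and then on $\{\psi>D\}$ by unique continuation.

2) Let $E_k=e^{(\tau+k\eta)(\psi-D)}$ and $u^0=u$. Suppose that $u^k$ is a cocycle with $E_ku^k\in L^2$. Project it orthogonally, for the norm $\|E_k\,\cdot\,\|$, onto the closure of $\dd C_c^\infty(\{\psi>D\})$. By \eqref{car0}, the projection is $\dd w^k$ with $\|E_kw^k\|_1\leq C\|E_ku^k\|$, where $m$ is taken at $\tau+k\eta$.

Set $u^{k+1}=u^k-\dd w^k$. Then $E_ku^{k+1}$ solves the second system above, so $\|E_{k+1}u^{k+1}\|\leq C_2\|E_ku^k\|$ by \eqref{agmon}. Choose $C_1$ with $e^{\eta C_1}=2C_2$. On $\{\psi>D+C_1\}$ we have $E_0\leq(2C_2)^{-k}E_k$. Hence $u^k\to0$ there, and $w=\sum w^k$ converges with the stated bound.
\end{proof}

\begin{corr}\label{pull}
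There is $R_0$ such that, with $D_s=3\log(1+\sigma)+R_0$, the following holds for $|s|\geq C_0$.

1) The class of a compactly supported cocycle $u$ contains a cocycle $u'$ supported in $\{r\leq D_s\}$ with $\|e^{\sigma r}u'\|\leq C\|e^{(\sigma+1/4)r}u\|$.

2) For each $\eps>0$ there is $R_\eps$, independent of $s$, such that the class of a cocycle $u$ supported in $\{r\leq D_s\}$ contains a cocycle $u'$ supported in $\{r\leq R_\eps\}$ with $\|e^{\sigma r}u'\|\leq C_\eps e^{\eps\sigma}\|e^{\sigma r}u\|$.
\end{corr}
\begin{proof}
For admissible $(s,\tau,D)$, take $w$ from part 2) of Proposition \ref{hartogs}. It vanishes near infinity by part 1). Put $u'=u-\dd(\chi w)$, where the cutoff $\chi$ rises from $0$ to $1$ in $\{D+C_1<\psi<D+C_1+1\}$. Then $u'=(1-\chi)u-[\dd,\chi]w$ is supported in $\{\psi\leq D+C_1+1\}$.

For 1), take $\delta=\frac14$ and $D=3\log(4C_0(1+\sigma))$. Then $\tau|\psi-r|$ is bounded on $\{\psi>D\}$, and the estimate follows.

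For 2), suppose that $u$ is supported in $\{\psi\leq D+C_1+2\}$ with $e^{D/3}\geq2C_0$, and take $\delta=\frac14+2C_0\sigma e^{-D/3}$. On the layer $D\leq\psi\leq D+C_1+2$ we have $|\tau(\psi-D)-\sigma(r-D)|\leq C+C\sigma e^{-D/3}$. So the support shrinks by one unit, and $\|e^{\sigma r}u\|$ grows by a factor at most $C\exp(C\sigma e^{-D/3})$. Repeating this down to $D=R$ costs at most $C^{D_s}\exp(C\sigma e^{-R/3})$. Now take $R$ large.
\end{proof}

For $\uu\in H(\la)$, let $\|\uu\|_s$ be the infimum of $\|e^{\sigma r}u\|$ over representatives supported in $\{r\leq D_s\}$. This is a norm, because $\dd$ is injective with closed range on $H^2$ functions supported in that compact set.

\subsection{Existence and continuation}

\begin{prop}\label{exist}
For all large real $s$, we have $H(s^2)\neq0$.
\end{prop}
\begin{proof}
Let $\Phi_\xi=S^2_\xi(y)-S^1_\xi(x)$ be normalized invariantly. Given $(x,y)$ with $r$ large, choose $y'$ and $\xi$ as in Lemma \ref{compare}. Near $(x,y)$, the function
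\[
(x_1,y_1)\mapsto G^2_s(y',y_1)\,e^{\Phi_\xi(x_1,y')}
\]
is annihilated by $L_1$ and $L_2$. By \eqref{Ggrad} and \eqref{holder}, two such functions attached to nearby points have ratio $1+O(e^{-r/2})$. By elliptic estimates, this holds in $C^2$.

A partition of unity on $Z$ therefore gives a function $V_0\asymp G_s^2(y',y)$ near infinity with $|\dd V_0|\leq Ce^{-r/2}V_0$. Put $\tau=s+\frac14$. By \eqref{Gsize},
\[
V_0\in L^2,\qquad e^{\tau\psi}\dd V_0\in L^2,\qquad e^{\tau\psi}V_0\notin L^2 .
\]
Proposition \ref{hartogs} gives $w\in e^{-\tau\psi}L^2$ with $\dd w=\dd V_0$ near infinity. Then $V=V_0-w$ is an $L^2$ solution of $\dd V=0$ near infinity, and it does not have compact support.

Let $\chi$ be a cutoff equal to $1$ near infinity and supported where $\dd V=0$. The cocycle $\dd(\chi V)$ has compact support. If it were $\dd w'$ with $w'$ compactly supported, then $\chi V-w'$ would be a nonzero $L^2$ solution of $(L_1+L_2)v=0$ on $Z$. This is impossible, as $s^2>0$.
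\end{proof}

\begin{prop}\label{continue}
There is a holomorphic vector bundle $\mc E\to\cc$ of positive rank with fibres $\mc E_\la\subset H(\la)$. Its holomorphic sections are locally represented by holomorphic families of $L^2$ cocycles supported in a fixed set $\{r\leq R_1\}$.
\end{prop}
\begin{proof}
Fix $\la_0$. For $\tau$ large, $(s,\tau,3\log(2C_0))$ is admissible for all $\la$ near $\la_0$. We work in the spaces $e^{-\tau\psi}H^k(Z)$ and indicate $\la$ by a subscript. By Proposition \ref{hartogs}, $H(\la)$ is the space of cocycles in $e^{-\tau\psi}L^2$ modulo $\dd_\la(e^{-\tau\psi}H^2)$.

The operator $\dd_{\la_0}$ is injective by Proposition \ref{hartogs} and unique continuation. It has closed range by \eqref{car0} and ellipticity. For $\la$ near $\la_0$, the operator $\dd_\la$ followed by the projection onto that range is still an isomorphism. So each class has a unique representative with $\dd_{\la_0}^*u=0$. In other words, $H(\la)\simeq\ker T_\la$, where
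\[
T_\la u=(L_1u_2-L_2u_1,\ \dd_{\la_0}^*u),\qquad T_\la:e^{-\tau\psi}H^2\to e^{-\tau\psi}L^2 .
\]
This family is holomorphic and uniformly elliptic. By \eqref{car1}, $T_{\la_0}$ has finite dimensional kernel and closed range. The Lyapunov--Schmidt reduction identifies $\ker T_\la$ with the kernel of a holomorphic family of linear maps on $\ker T_{\la_0}$. Thus the kernels form a holomorphic bundle over a punctured neighbourhood of $\la_0$. As there is only one complex variable, this bundle extends across $\la_0$, with fibre contained in $\ker T_{\la_0}$. Its rank does not depend on $\la_0$, and it is positive by Proposition \ref{exist}.

Let $u_\la$ be a local holomorphic section, and let $w_\la$ be its primitive near infinity from Proposition \ref{hartogs}. We have
\[
\dd_\la(w_\la-w_\mu)=u_\la-u_\mu-(\la-\mu)(w_\mu,w_\mu).
\]
The uniqueness and the estimate in that proposition show that $w_\la$ is continuous in $\la$, and then that its difference quotients converge. Each step shrinks the neighbourhood of infinity by a fixed amount. So $u_\la-\dd_\la(\chi w_\la)$ is a holomorphic family supported in $\{r\leq R_1\}$, with $R_1$ independent of $\la_0$. Such a family projects holomorphically to $\ker T_\la$ for any other choice of $\la_0$ and $\tau$. Hence the local bundles glue holomorphically.
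\end{proof}

\section{High energy estimates}\label{sec4}

The aim of this section is the following bound, which includes the frequencies $s\in i\rr$.

\begin{theo}\label{high}
There is $N$ such that, for all large $|s|$, we have $\dim H(s^2)\leq1$. For $\uu\in H(s^2)$, the operator $U'U$ acts on solutions of $L_1f=0$ as a scalar $c(\uu)$, and
\[
\|\uu\|_s^2\leq|s|^N|c(\uu)| .
\]
\end{theo}

\subsection{Approximate plane waves}
Put $\Lambda=\log|s|$. A quantity is \emph{negligible} if it is $O(|s|^{-\infty})$. The next lemma concerns either of the two manifolds.

\begin{lemm}\label{param}
For $|s|$ large and $\sigma\geq-\frac1{10}$, there is a symmetric invariant kernel $\GG$ with the following properties on $\{d=d(p,x)\leq2\Lambda^2\}$.

1) $L_x\GG(p,x)=\delta_p+\mc R(p,x)$, where $e^{\sigma d}J^{1/2}\mc R$ is uniformly negligible. Also $|\GG|\leq|s|^Ce^{-\sigma d}J^{-1/2}\max(1,d^{1-n})$.

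2) For $d\geq1$, $\GG=c_ns^{(n-3)/2}e^{-sd}J^{-1/2}(1+o(1))$, where the error is $o(1)$ with each of its $x$-derivatives.

3) If $d(o,x)\leq\rho$ and $(p|q)_o\geq T\geq\rho+2$, then
\begin{equation}\label{forget}
\frac{\GG(p,x)}{\GG(p,o)}=\frac{\GG(q,x)}{\GG(q,o)}\exp\Big(O\big(|s|e^{-(T-\rho)/2}\big)+O(|s|^{-\infty})\Big).
\end{equation}
\end{lemm}
\begin{proof}
We use Hadamard's parametrix $\sum_{k\leq N}h_k(p,x)F_k(d)$, see \cite[Section 17.4]{Ho2}. Here
\[
F_k(d)=2(4\pi)^{-n/2}(d/2s)^{k+1-n/2}K_{k+1-n/2}(sd),
\]
and the $h_k$ are the heat coefficients. They are symmetric because the heat kernel is. The remainder is $-(\Delta h_N)F_N$.

For $d\geq1$, expand the Bessel functions. This turns $\sum h_kF_k$ into a formal solution $c_ns^{(n-3)/2}\exp(-sd-\sum_{k\geq0}s^{-k}\phi_k)$, with $\phi_0=\frac12\log J$ and
\[
2\cjg\nabla d_p,\nabla\phi_{k+1}\cjd=\Delta\phi_k-\sum_{l=0}^k\cjg\nabla\phi_l,\nabla\phi_{k-l}\cjd .
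\]
By Lemma \ref{transport} and induction, each $d\phi_k$ is tame, and so $\phi_k=O(d)$. Comparing coefficients, $d^kh_k/h_0$ is a polynomial in $d^{-1},\phi_1,\dots,\phi_k$. So it grows at most polynomially in $d$, as do its derivatives.

Now let $N\to\infty$ slowly enough with $|s|$. This gives 1) and 2), and the formal series becomes a uniform asymptotic expansion of $\GG$ on $\{1\leq d\leq2\Lambda^2\}$. Integrating the differences of $\nabla d_p$ and of the $d\phi_k$ along $[o,x]$ gives 3).
\end{proof}

We normalize the Busemann functions so that $b^1_\xi(o_1)=0$ and $\beta_\xi=b^2_\xi-b^1_\xi$. On $X_i$, let $p$ be the point of $[o_i,\xi)$ at distance $\Lambda^2$ from $o_i$, and set
\[
k^i_\xi=e^{-sb^i_\xi(o_i)}\,\GG_i(p,\cdot)/\GG_i(p,o_i).
\]
For each fixed $K$, we have $k_\xi=e^{-sb_\xi-j_\xi/2}(1+o(1))$ on $B(o,K\Lambda)$, with derivatives of the error. For a family $w_\xi$, write $w_\xi\equiv0$ if
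\[
\sup_\xi\|e^{\sigma b_\xi}w_\xi\|_{L^2(B(o,K\Lambda))}\ \text{ is negligible for every }K .
\]
Thus $Lk_\xi\equiv0$. On $B(o,K\Lambda)$, volumes and the factors $e^{\pm j_\xi}$ are bounded by $|s|^{C_K}$. Exponents written $C$ will not depend on $K$.

\begin{lemm}\label{arith}
For large $\omega$ there is $\gamma\in\Gamma$ with $d(o,\gamma o)\leq C\log\omega$ and $\operatorname{dist}(\omega\ell(\gamma),\pi\zz)\geq\frac12$.
\end{lemm}
\begin{proof}
Let $[\xi,\xi',\eta,\eta']=(\xi|\eta)_o-(\xi'|\eta)_o+(\xi'|\eta')_o-(\xi|\eta')_o$. Fix distinct $\xi',\eta,\eta'$. This cross-ratio tends to infinity as $\xi\to\eta$. So its values fill an interval as $\xi$ runs over a suitable compact arc avoiding the three points. Choose $\xi$ on this arc with $2\omega[\xi,\xi',\eta,\eta']\in\frac\pi2+\pi\zz$.

By the closing lemma, there are $\gamma_1,\gamma_2$ with lengths in $[2\log\omega,C\log\omega]$ such that $(\gamma_1^+,\gamma_1^-)$ and $(\gamma_2^+,\gamma_2^-)$ are within $\omega^{-2}$ of $(\xi,\eta)$ and $(\xi',\eta')$, in the metric $e^{-(\cdot|\cdot)_o}$. Then $\zeta=(\gamma_1\gamma_2)^+$ and $\gamma_2\zeta$ are within $C\omega^{-2}$ of $\xi$ and $\xi'$. For any $\gamma\neq1$ and $\zeta\neq\gamma^-$,
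\[
b_\zeta(\gamma^{-1}o)-b_\zeta(o)=\ell(\gamma)+2(\gamma\zeta|\gamma^-)_o-2(\zeta|\gamma^-)_o .
\]
The left side is a cocycle in $(\gamma,\zeta)$. Therefore
\[
\ell(\gamma_1\gamma_2)-\ell(\gamma_1)-\ell(\gamma_2)=2[\zeta,\gamma_2\zeta,\gamma_1^-,\gamma_2^-]=2[\xi,\xi',\eta,\eta']+O(\omega^{-2}).
\]
Since $\pi/6>1/2$, one of $\gamma_1,\gamma_2,\gamma_1\gamma_2$ has the required property.
\end{proof}

\subsection{Intertwiners preserve plane waves}
In the next two propositions, $s\to\infty$ along a sequence, and $u$ is a sequence of cocycles with
\begin{equation}\label{normal}
\supp u\subset\{r\leq D_s\},\qquad\|e^{\sigma r}u\|=O(1).
\end{equation}
Note that $D_s\leq4\Lambda$. After passing to a subsequence and possibly conjugating, we assume that either $\sigma\geq\frac1{10}$ throughout, or $\sigma<\frac1{10}$ and $\omega>0$ throughout. Both propositions also hold with the two manifolds exchanged.

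\begin{prop}\label{plane}
There are numbers $a(\xi)=O(|s|^C)$, linear in $u$, such that $Uk^1_\xi\equiv a(\xi)k^2_\xi$. If $a(\xi_s)$ is negligible for one sequence of points $\xi_s$, then $\sup_\xi|a(\xi)|$ is negligible.
\end{prop}
\begin{proof}
We drop the index $2$ and put $w=Uk^1_\xi$. The cocycle identity gives $Lw=\int u_2\,L_1k^1_\xi\,dx\equiv0$. By $|\beta_\xi|\leq r$, \eqref{jac} and \eqref{normal},
\begin{equation}\label{wbound}
\|e^{\sigma b_\xi+j_\xi/2}w\|_{L^2(B)}\leq|s|^C
\end{equation}
for all unit balls $B$ at distance $O(\Lambda)$ from $o$. By the equation, such a bound also holds for $\nabla w$.

Fix $K$, and let $D=K'\Lambda$ with $K'$ much larger than $K$. Let $\chi$ be a radial cutoff equal to $1$ on $B(o,D)$ and supported in $B(o,D+1)$. By Lemma \ref{param}, on $B(o,K\Lambda)$ and up to a negligible error in the weighted norm,
\begin{equation}\label{kirch}
w(y)=\int\GG(y,z)\,[L,\chi]w(z)\,dz .
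\end{equation}

\textbf{The case $\sigma\geq\frac1{10}$.} For $z$ in the shell $D\leq d_o\leq D+1$, let $T=(z|\xi)_o$, and let $q$ be the point of $[o,\xi)$ at distance $T$ from $o$. Then
\[
d(o,z)+b_\xi(z)-b_\xi(o)=2(d(o,z)-T),\qquad J(o,z)^{-1/2}e^{-j_\xi(z)/2}\asymp J(q,z)^{-1},
\]
the second relation by \eqref{mult}. The integral of $J(q,z)^{-1}$ over the part of the shell where $T$ lies in a given unit interval is bounded. Hence
\begin{equation}\label{mass}
\int|\GG(o,z)|\,|[L,\chi]w(z)|\,dz\leq|s|^C|k_\xi(o)| .
\end{equation}
Where $T\leq D/2$ we have $d(y,z)+b_\xi(z)-b_\xi(y)\geq D/2$. By the same summation, this part contributes at most $|s|^{C_K}e^{-D/20}e^{-\sigma b_\xi(y)}$ to \eqref{kirch}. Where $T\geq D/2$, \eqref{forget} gives
\[
\GG(y,z)=\GG(o,z)\,\frac{k_\xi(y)}{k_\xi(o)}\,\big(1+O(|s|^{C_K}e^{-D/4})\big).
\]
So on $B(o,K\Lambda)$, the function $w$ is a multiple of $k_\xi$ up to a weighted error $|s|^{C_K-K'/20}$. Define $a(\xi)k_\xi$ as the orthogonal projection of $w$ onto $k_\xi$ in $L^2(B(o,1),e^{2\sigma b_\xi}dy)$. As $K'$ is arbitrary, $w\equiv a(\xi)k_\xi$.

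\textbf{The case $\sigma<\frac1{10}$.} Now $D_s$ is bounded. We use semiclassical wave front sets with parameter $1/\omega$, see \cite{Zw}. Take any sequence of points $\xi$ and of unit balls at distance $O(\Lambda)$ from $o$. Move the balls into a compact set by elements of $\Gamma$, and pass to a subsequence along which the translates of $\xi$ converge. We claim that the wave front set of $w$ then lies in the union of the graphs of $-db_\xi$ and $db_\xi$. Since the sequences are arbitrary, the estimates that follow from this claim are uniform.

As $Lw\equiv0$, the wave front set is a union of unit speed geodesics. Let $c$ be a geodesic with neither endpoint equal to the limit of $\xi$. For a large fixed $T$, no geodesic of $X_1$ issuing from $\xi$ meets both of the compact sets $K_\pm=\{x:r(x,c(\pm T))\leq D_s+1\}$. On compact sets, $k^1_\xi$ is a WKB solution with phase $-b^1_\xi$. Multiply its amplitude by a cutoff on one horosphere and solve the transport equations again. On any given compact set, this writes $k^1_\xi=f_++f_-$, where $L_1f_\pm$ is negligible and $f_\pm$ is negligible on $K_\pm$. Then $L_2Uf_\pm$ is negligible near $c([-T,T])$, and $Uf_\pm$ is negligible near $c(\pm T)$. By propagation of singularities, $c$ lies in neither wave front set. This proves the claim.

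Quantize a cutoff to a neighbourhood of the graph of $-db_\xi$, using a $\Gamma$-invariant atlas. This gives $w=w_++w_-$, where $w_\pm$ has wave front set in the graph of $\mp db_\xi$, satisfies \eqref{wbound}, and has $Lw_\pm\equiv0$.

Apply \eqref{kirch} to $w_+$. Let $z_0$ be the point of $[o,\xi)$ at distance $D$ from $o$. If $z$ is in the shell and $|\nabla d_y+\nabla b_\xi|(z)<1$, then $z$ is at bounded distance from $[y,\xi)$, and hence from $z_0$. So the part of the integral outside a fixed ball around $z_0$ is negligible, by nonstationary phase. On that ball we use \eqref{mass} and \eqref{forget}. We find that $w_+$ is a multiple of $k_\xi$ up to $|s|^{C_K}e^{-D/2}$.

The same argument applies to $w_-$, with the kernel and the plane wave $\tilde k_\xi$ associated with $-s$. The bound \eqref{mass} then loses a factor $e^{2\sigma D}\leq e^{D/5}$, which is harmless. Define $a$ and $\tilde a$ by projecting onto the asymptotically orthogonal pair $k_\xi,\tilde k_\xi$ on $B(o,1)$. Then
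\begin{equation}\label{two}
w\equiv a(\xi)k_\xi+\tilde a(\xi)\tilde k_\xi .
\end{equation}

\textbf{Dependence on $\xi$.} This step applies in both cases, and to $\tilde a$ as well as to $a$. By \eqref{forget} and \eqref{holder},
\[
|a(\xi)-a(\xi')|\leq|s|^Ce^{-(\xi|\xi')_o/2}+O(|s|^{-\infty}).
\]
Let $d(o,\gamma o)\leq K\Lambda$. By \eqref{forget}, $k^i_{\gamma\xi}\circ\gamma=\mu_ik^i_\xi$ up to a negligible relative error, for some constants $\mu_i$. The constant $b^i_{\gamma\xi}\circ\gamma-b^i_\xi$ is the same for $i=1,2$, because $\beta$ is invariant. So $|\mu_1/\mu_2|\leq|s|^{C_K}$. As $U$ is equivariant,
\[
|a(\gamma\xi)|\leq|s|^{C_K}|a(\xi)|+O(|s|^{-\infty}).
\]
By cocompactness, for any $\xi$ and $\xi_s$ there is such a $\gamma$ with $(\gamma\xi_s|\xi)_o\geq K\Lambda-C$. If $a(\xi_s)$ is negligible, we get $\sup|a|=O(|s|^{C-K/2})$ for every $K$.

\textbf{The coefficient $\tilde a$.} In the second case, take $\gamma$ from Lemma \ref{arith} and $\xi=\gamma^+$. Composition with $\gamma$ multiplies $k^1_\xi$ and $\tilde k^2_\xi$ by constants $\mu$ and $\tilde\mu$, up to negligible errors. Since $\ell$ and $\per_j$ are the same for the two metrics, $\mu/\tilde\mu=e^{2s\ell(\gamma)}(1+o(1))$. This stays away from $1$. Equivariance of $U$ and \eqref{two} show that $(\mu/\tilde\mu-1)\tilde a(\gamma^+)$ is negligible. By the previous step, $\tilde a$ is uniformly negligible.
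\end{proof}

\begin{prop}\label{small}
If $U'k^2_\xi\equiv0$, then $\|\uu\|_s\to0$.
\end{prop}
\begin{proof}
Let $D=K\Lambda$ with $K$ large, and put $V(x,y)=\int\GG_2(y,y')u_2(x,y')\,dy'$. The kernel $\GG_2$ is a parametrix in both variables, and $L_1u_2=L_2u_1$. Hence $e^{\sigma r}(\dd V-u)$ is negligible in $L^2(\{r\leq D+3\})$.

Let $x$ range over a relatively compact fundamental domain $F$, and let $d(o_2,y)=D+O(1)$. Let $\xi$ be the endpoint of the ray from $o_2$ through $y$. By \eqref{forget}, on the support of $u_2(x,\cdot)$,
\[
\GG_2(y,y')=\GG_2(y,o_2)\,e^{sb^2_\xi(o_2)}k^2_\xi(y')\big(1+O(|s|^Ce^{-D/2})\big).
\]
The main term contributes a multiple of $U'k^2_\xi$ to $V$. By \eqref{model}, $r(x,y)=d(o_2,y)-b^2_\xi(o_2)+b^1_\xi(x)+O(e^{-D/2})$. Therefore
\[
\|e^{\sigma r}V(\cdot,y)\|_{L^2(F)}\leq|s|^Ce^{-D/2}J(o_2,y)^{-1/2}.
\]
Integrating in $y$, the $L^2$ norm of $e^{\sigma r}V$ on $\{|r-D|\leq3\}$ is at most $|s|^Ce^{-D/2}$. By the equations, such a bound also holds for $e^{\sigma r}\nabla V$ on $\{|r-D|\leq2\}$.

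Let $\chi$ be a cutoff equal to $1$ on $\{\psi\leq D\}$ and to $0$ on $\{\psi\geq D+1\}$. The cocycle $u-\dd(\chi V)$ represents $\uu$, and
\[
\|e^{(\sigma+1/4)r}(u-\dd(\chi V))\|\leq|s|^Ce^{-D/4}+O(|s|^{-\infty}).
\]
Take $K>4C$ and apply part 1) of Corollary \ref{pull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Fix $\xi_0$, and let $a,a'$ be the coefficients of $U,U'$ at $\xi_0$. The two propositions show that, under \eqref{normal},
\begin{equation}\label{crit}
\text{if $a$ or $a'$ is negligible, then }\|\uu\|_s\to0 .
\end{equation}

Suppose that $\dim H(s^2)\geq2$ along a sequence $s\to\infty$. Take an Auerbach basis of a two-dimensional subspace, with representatives of norm at most $2$. Some combination of them, with largest coefficient of modulus $1$, has $a=0$. Its class has norm at least $1$, which contradicts \eqref{crit}.

This dimension bound also applies to the pair $(M_1,M_1)$, for which $r=d$. For that pair, let $\mathbf 1$ be the class obtained from $(\delta_{\rm diag},\delta_{\rm diag})$ by subtracting $\dd$ of a properly supported parametrix. It acts on solutions as the identity, so it is nonzero. The two kernels
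\[
\int u_1(x,y)u_2(x',y)\,dy,\qquad\int u_2(x,y)u_1(x',y)\,dy
\]
form a cocycle, whose class is therefore $c(\uu)\mathbf 1$ for some number $c(\uu)$. If $u$ is supported in $\{r\leq D_s\}$, it follows that $U'Uf=c(\uu)f$ on $B(o_1,1)$ for every solution $f$ on $B=B(o_1,20\Lambda)$.

On $L^2(B,e^{2\sigma b_{\xi_0}}dx)$, the operator $\GG_1$ has polynomially bounded norm, and its remainder $\mc R$ has negligible norm. So
\[
f=k^1_{\xi_0}-\GG_1(1+\mc R)^{-1}L_1k^1_{\xi_0}
\]
is an exact solution on $B$, negligibly close to $k^1_{\xi_0}$. Hence $c(\uu)-aa'$ is negligible under \eqref{normal}.

If the stated inequality failed for every $N$, there would be a sequence with $\|\uu\|_s=1$ and $c(\uu)$ negligible. Along a subsequence, $a$ or $a'$ would be negligible, contrary to \eqref{crit}.
\end{proof}

\section{Rigidity}\label{sec5}

\subsection{Proof of Theorem \ref{green}}
By Theorem \ref{high}, $\mc E$ is a line bundle. It has a nowhere vanishing holomorphic section $\uu_\la$ over $\cc$.

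For large $|\la|$, the function $c(\uu_\la)$ is holomorphic and has no zero. It extends meromorphically to $\cc$ as $\int\phi\,U'Uf_\la/\int\phi f_\la$, where $f_\la$ solves $L_1f_\la=0$ in a large ball with boundary value $1$, and $\phi\geq0$ is a bump function at the centre. So it is a rational function times the exponential of an entire function. After rescaling the section it is rational. Then, for some $N$,
\begin{equation}\label{poly}
\|\uu_{s^2}\|_s\leq|s|^N\quad\text{for large }|s| .
\end{equation}

Fix $y_0\in X_2$ and put $\rho=r(\cdot,y_0)$. We show that $\rho$ has a zero. Suppose instead that $\min\rho\geq5\eps$, with $0<\eps<1$. Let $R=\max(R_1,R_\eps)+5$, let $\Omega\subset X_1$ be an open ball containing $\{\rho\leq R\}$, and let $\mc O=\Omega\cap\{\rho>R\}$. Write $\Delta_\Omega$ for the Dirichlet Laplacian, $-\mu_k$ for its distinct eigenvalues and $\Pi_k$ for the eigenprojectors.

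Take $\chi\in C_c^\infty(B(y_0,\eps))$. For a representative $u$ of $\uu_\la$ supported in $\{r\leq R-1\}$, define
\[
f_\la(x)=\int u_1(x,y)\chi(y)\,dy,\qquad v_\la=\big((\la-\Delta_\Omega)^{-1}f_\la\big)\big|_{\mc O}.
\]
A change of representative changes $f_\la$ by $L_1$ of a function supported in $\{\rho\leq R\}$. So $v_\la$ and $h_k=\Pi_kf_{-\mu_k}$ do not depend on the representative. By Proposition \ref{continue}, $v_\la$ is meromorphic on $\cc$, with at most simple poles at the $-\mu_k$ and residues $h_k|_{\mc O}$.

By \eqref{poly} and Corollary \ref{pull}, for large $|s|$ some representative satisfies
\begin{equation}\label{fbound}
\|e^{\sigma\rho}f_{s^2}\|\leq C|s|^Ne^{2\eps\sigma}.
\end{equation}
In particular $\|h_k\|$ grows at most polynomially. Thus
\[
w(t)=\sum_k\cos(t\sqrt{\mu_k})\,h_k
\]
is a distributional solution of the wave equation on $\rr\times\Omega$. For real $s\geq1$ we use the weighted energy estimate
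\[
\|e^{(s-1)\rho}(s^2-\Delta_\Omega)^{-1}f\|\leq\|e^{(s-1)\rho}f\| ,
\]
which holds because $\rho$ is $1$-Lipschitz. For $\phi\in C_c^\infty(\mc O)$ and large real $s$ it gives
\begin{equation}\label{decay}
|\cjg v_{s^2},\phi\cjd|\leq Cs^Ne^{-sT_\phi},\qquad T_\phi=\min_{\supp\phi}\rho-2\eps .
\end{equation}

The numbers $\cjg h_k,\phi\cjd$ decay rapidly, and
\[
e(s)=\cjg v_{s^2},\phi\cjd-\sum_k\frac{\cjg h_k,\phi\cjd}{s^2+\mu_k}
\]
is entire. By \eqref{fbound}, and by Weyl's law and the maximum principle near the points $\pm i\sqrt{\mu_k}$, it is $O(|s|^{N'}e^{2\eps|\mathrm{Re}\,s|})$ for some $N'$. It tends to zero along the real axis. The Phragm\'en--Lindel\"of principle in each quadrant shows that it is a polynomial, so $e=0$.

Therefore $s\cjg v_{s^2},\phi\cjd$ is the Laplace transform of the bounded function $\cjg w(t),\phi\cjd$. By \eqref{decay}, this function vanishes for $|t|<T_\phi$. Hence
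\[
w(t,x)=0\quad\text{for }x\in\mc O,\ |t|<\rho(x)-2\eps .
\]

We now use Tataru's theorem \cite{Ta} in its global form \cite{KKL}. It says that a wave on $\rr\times\Omega$ which vanishes near $(-T,T)\times\{x\}$ vanishes on $\{(t,x'):|t|+d(x,x')<T\}$. (The ball $\Omega$ is convex, and $w$ may be mollified in $t$.) By \eqref{ray}, for each $x'\in\Omega$ there is $x\in\mc O$ with $\rho(x)=\rho(x')+d(x,x')$. So $w=0$ on $(-\eps,\eps)\times\Omega$, and all the $h_k$ vanish.

It follows that $v_\la=0$. For large real $s$, the function $f_{s^2}$ is then $L_1$ of a compactly supported function, so its integral against $e^{-S^1_\xi}$ is zero. Since $\chi$ was arbitrary, $Ue^{-S^1_\xi}$ vanishes on $B(y_0,\eps)$, and hence everywhere by unique continuation. This forces $c(\uu_{s^2})=0$, which contradicts Theorem \ref{high}.

So for each $y\in X_2$ there is $x\in X_1$ with $r(x,y)=0$. By symmetry, the same holds with the manifolds exchanged. By \eqref{rough}, the invariant set $\{r=0\}$ is the graph of a distance preserving bijection $X_1\to X_2$. This is the required equivariant isometry. \qed

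\subsection{Proof of Corollary \ref{covers}}
The group $\Gamma$ is torsion free, hyperbolic and cubulated. So it is virtually special \cite{Ag}, and hence omnipotent \cite{Wi}. Omnipotence means the following. Let $\gamma_1,\dots,\gamma_k\neq1$ be such that no two have conjugate nontrivial powers. Then there is $K$ such that, for any positive integers $e_i$, some finite quotient gives $\gamma_i$ the order $Ke_i$ for all $i$.

Fix $\gamma\neq1$. If $\gamma'$ is not conjugate to $\gamma^{\pm1}$, then $\gamma$ and $\gamma'$ have different orders in some finite quotient. To see this, apply omnipotence to the pair, or to a common root if $\gamma$ and a conjugate of $\gamma'$ lie in one cyclic subgroup.

Let $\Gamma_k$ be a decreasing cofinal sequence of normal subgroups of finite index. Let $\chi_k$ be the indicator function of those $\gamma'$ for which $\cjg\gamma'\cjd$ and $\cjg\gamma\cjd$ have conjugate images in $\Gamma/\Gamma_k$. Then $\chi_k$ decreases to the indicator of the conjugacy classes of $\gamma$ and $\gamma^{-1}$.

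By Artin's induction theorem, $\chi_k$ is a rational combination of permutation characters. If $\chi$ is the permutation character of $\Gamma/\Gamma'$, the heat trace of $\Gamma'\backslash X_i$ is $\sum_{[\gamma']}\chi(\gamma')\Theta^i_{\gamma'}$. So $\sum_{[\gamma']}\chi_k(\gamma')\Theta^i_{\gamma'}$ is the same for $i=1,2$. Let $k\to\infty$ and use $\Theta_\gamma=\Theta_{\gamma^{-1}}$. We obtain $\Theta^1_\gamma=\Theta^2_\gamma$, and Theorem \ref{main} applies. \qed

\end{document}
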